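\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Zi}{\mathbb{Z}[i]}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{An aperiodic rep-tile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A planar rep-tile is a compact set with non-empty interior that can be cut
into finitely many congruent smaller copies of itself. Every rep-tile tiles
the plane, and an old question asks whether it can always do so
periodically. We answer this in the negative by constructing a connected
planar rep-tile none of whose tilings has a translational symmetry.
\end{abstract}

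\maketitle

\section{Introduction}

A \emph{rep-tile} is a compact set $X\subset\mathbb{R}^n$ with non-empty
interior which is the union of finitely many, and at least two, congruent
sets that are similar to $X$ and have disjoint interiors. The notion is due
to Golomb \cite{Golomb} and was popularized by Gardner \cite{Gardner63}.
Repeated enlargement and subdivision show that $X$ admits a \emph{tiling},
that is, a covering of $\mathbb{R}^n$ by congruent copies of $X$ with
disjoint interiors. The tilings obtained in this way are often non-periodic;
see \cite{BMT} for a fractal example. However, the familiar rep-tiles, such
as the chair, the sphinx and the pinwheel triangle, have periodic tilings as
well. Is there a rep-tile that cannot tile the plane periodically? Gardner
records this question, and attributes it to Golomb, in the addendum to the
chapter on rep-tiles in \cite{Gardner01}.\footnote{We give this attribution
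from memory and have not checked the wording.} There is a positive result
for rep-tiles whose pieces are translates of one another: Lagarias and Wang
proved that every integral self-affine tile with a standard digit set has a
lattice tiling \cite{LW}.

A shape that admits tilings, but no periodic ones, is an \emph{aperiodic
monotile}. Socolar and Taylor found a disconnected planar example \cite{ST},
and Smith, Myers, Kaplan and Goodman-Strauss found a polygonal one, the hat
\cite{hat}. Greenfeld and Tao found translational examples in high
dimensions \cite{GT24}, and there is now one in dimension three
\cite{OpenAI}. The closest earlier result to ours is the Chair44 tile of
Tsiokos \cite{Tsiokos}, which Goodman-Strauss describes as the first
aperiodic monotile to enforce a rep-tile rule \cite{GS}. It is a
three-dimensional chair with markings. Without the markings it is a rep-tile
but tiles periodically. When the markings are turned into bumps and dents it
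is aperiodic, but its supertile is no longer similar to it. As far as we
know, no shape in any dimension has been shown to be both a rep-tile and an
aperiodic monotile. We show that such a shape exists in the plane.

\begin{theorem}\label{main}
There is a connected rep-tile $X\subset\mathbb{R}^2$, equal to the closure
of its interior, such that no tiling of the plane by congruent copies of $X$
is invariant under a non-zero translation.
\end{theorem}

The copies in a tiling may be placed by arbitrary isometries. The set $X$ is
defined by a limit, and its subdivision has a very large number of pieces,
of both handednesses. We do not claim that its interior is connected, and
the question remains open for polygons and for topological disks.

Our starting point is the construction of Blair, Marley and Richards
\cite{BMR}, which builds on work of Adams \cite{Adams} and was developed
further under the name \emph{cube swapping} in \cite{BCKS}. One removes a
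part of a tile and attaches an image of that part elsewhere, so that each
hole is filled by another copy of the tile. In those papers the swap is used
to prescribe the topology of a rep-tile. We use it to restrict the tilings,
and we do so twice. A swap between a tile and its mirror images imposes an
arbitrary periodic pattern. Later, swaps between supertiles change the shape
of a supertile until, in the limit, it is the shape of the tile itself.

The second use requires a substitution with a single prototile, so that each
small tile is determined by one large tile. We obtain one from the
fixed-point method of Durand, Romashchenko and Shen \cite{DRS}, arranged so
that no step of the computation combines information from two large tiles.

Section \ref{prelim} contains terminology. Sections \ref{puzzles} and
\ref{rules} encode Boolean constraints in a single tile, and Section
\ref{fixed} constructs the substitution. In Section \ref{reptiles} we build
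the rep-tile, and in Section \ref{aperiodic} we prove that it is aperiodic.

\section{Preliminaries}\label{prelim}

We identify $\mathbb{R}^2$ with $\mathbb{C}$. Let $K=\{\pm1,\pm i\}$, acting
by rotations, and let $G$ be the group of order $8$ generated by $K$ and
complex conjugation. Let $\Gamma$ be the group of isometries
$(x,g)\colon z\mapsto x+gz$ with $x\in\Zi$ and $g\in G$. An isometry
$\gamma$ is \emph{located} at $\gamma(0)$, and $t+\gamma$ denotes $\gamma$
followed by translation by $t$. For a positive integer $\lambda$ put
$(x,g)^{(\lambda)}=(\lambda x,g)$. This is a homomorphism from $\Gamma$ onto
a subgroup $\Gamma^{(\lambda)}$ of index $\lambda^2$. A statement in square
brackets stands for $1$ if it is true and for $0$ otherwise.

\begin{definition}
A \emph{rule} is a finite non-empty set $O\subset\Gamma$. For
$\beta\in\Gamma$, the set $\beta O$ is a \emph{test}, located at $\beta(0)$.
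A set $A\subset\Gamma$ \emph{passes} this test if $|A\cap\beta O|=1$. A
\emph{solution} of a finite non-empty set of rules $\cR$ is a set
$A\subset\Gamma$ that passes all tests of all rules in $\cR$. A
\emph{period} of $A$ is a vector $t$ with $t+A=A$.
\end{definition}

The set $\cS$ of solutions is invariant under left multiplication by
$\Gamma$. We now combine the rules into one disconnected tile. The idea of
combining several tiling equations into one is taken from Greenfeld and Tao
\cite{GT23}.

Let $\Delta$ be the triangle with vertices $0$, $\frac12$ and
$\frac{1+i}2$. It is a fundamental domain for $\Gamma$, and the reflections
in its sides generate $\Gamma$. The rules $O$ and $\beta O$ have the same
tests. We may therefore list the rules as $O_0,\dots,O_J$, where $1\in O_0$
and the list contains $\tau O_0$ for each of these three reflections $\tau$.
In the interior of $\Delta$ choose disjoint, pairwise non-congruent scalene
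triangles $\Delta_1,\dots,\Delta_J$ of equal area. Take them so small that
the closure $\Delta_0$ of the rest of $\Delta$ has larger area than they do.
Put
\[
F_j=O_j^{-1},\qquad Q=\bigcup_{j=0}^J F_j\Delta_j .
\]

\begin{lemma}\label{rigid}
If $A\in\cS$, then the sets $aQ$, $a\in A$, tile the plane. Conversely, if
$\Phi$ is a family of isometries containing the identity and the sets
$\phi Q$, $\phi\in\Phi$, tile the plane, then $\Phi\in\cS$.
\end{lemma}

\begin{proof}
For $A\subset\Gamma$, the piece $\beta\Delta_j$ is covered
$|A\cap\beta O_j|$ times by the sets $aQ$. So we need only show that
$\Phi\subset\Gamma$.

The pieces $\phi f\Delta_j$, with $\phi\in\Phi$ and $f\in F_j$, tile the
plane and have connected interiors. Let $\mathcal{B}=\Gamma\cap\Phi F_0$,
which is non-empty. Let $\beta\in\mathcal{B}$ and $j\geq1$. A piece that
overlaps the hole $\beta\Delta_j$ of $\beta\Delta_0$ lies inside that hole,
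and by area it equals the hole. The choice of the triangles then gives
$\beta\in\Phi F_j$. Taking $F_j=F_0\tau$, we get $\beta\tau\in\mathcal{B}$.
Hence $\mathcal{B}=\Gamma$. For any $\phi\in\Phi$, the piece $\phi\Delta_0$
does not fit in a hole. It therefore overlaps a piece $\psi f\Delta_0$ with
$\psi\in\Phi\cap\Gamma$, and so $\phi=\psi\in\Gamma$.
\end{proof}

In particular, every solution has $1/\area(Q)$ elements per unit area. We
measure how far a compact set $X$ is from $Q$ by
\[
E(X)=\int_{X\triangle Q}(1+|z|)^2\,dz ,
\]
where $dz$ is area measure and $\triangle$ is symmetric difference.

The rules we need will be built from periodic Boolean constraints of the
following kind.

\begin{definition}
A \emph{system} $\cC$ consists of a finite set of \emph{names} and a finite
non-empty set of \emph{clauses}. A clause is a list of three pairs
$(v_j,n_j)$, not necessarily distinct, where $v_j$ is a name, $n_j\in\Zi$
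and $|n_j|\leq2$. An \emph{assignment} gives a value in $\{0,1\}$ to a
variable $x_v(z)$ for each name $v$ and each \emph{cell} $z\in\Zi$. The
clause \emph{holds at} $z$ if $\sum_j x_{v_j}(z+n_j)=1$. A solution of $\cC$
is an assignment for which every clause holds at every cell.
\end{definition}

Systems can express Boolean circuits, as Schaefer observed \cite{Schaefer}.
The clause $(o,o,t)$ forces $o=0$ and $t=1$, and then $(x,x',o)$ says that
$x'=\neg x$. The clauses $(\neg x,a,b)$, $(y,b,c)$, $(\neg z,c,d)$, with new
names $a,b,c,d$, can be satisfied exactly when $x\vee y\vee z$. So each gate
can be expressed by a bounded number of clauses with their own auxiliary
names. We fix values for these auxiliary variables as functions of the
inputs of the gate.

When we say that an object is computed in polynomial time, all integers
describing it are written in unary, so they too are polynomially bounded.

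\section{Systems as puzzles}\label{puzzles}

In \cite{tromino}, periodic Boolean constraints are encoded in tilings of a
periodic subset of the plane by trominoes. We need an encoding of this type
in which no tile depends on more than one clause. In particular we cannot
use crossover gadgets, so we connect gadgets at long range instead.

Let $\Xi=\frac{1+i}{2}+\Zi$. A \emph{puzzle} consists of a finite set
$T\subset\Zi$, a set of \emph{sites} $P\subset\Xi$ and a set of \emph{slots}
$Z\subset\Xi$. A solution gives each site $p$ a \emph{state} $g_p\in K$ in
such a way that the sets $p+g_pT$ partition $Z$.

\begin{theorem}\label{puzzle}
From a system $\cC$ one can compute in polynomial time a power $\rho$ of
$2+i$ and a puzzle $(T,P,Z)$ with the following properties, where
$\nu=\rho^3$.
\begin{enumerate}
\item We have $P=\bigsqcup_{h\in K}hP_0$ and $Z=\bigsqcup_{h\in K}hZ_0$,
where $P_0$ and $Z_0$ are invariant under $2\nu\Zi$. The map
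$P/2\nu\to\Xi/2\rho$ is bijective, and the maps $P/2\nu\to\Xi/\nu$ and
$Z/2\nu\to\Xi/\nu$ are injective.
\item Each solution of the puzzle determines a solution of $\cC$. If the
first has period $2\nu t$, then the second has period $t$.
\item Each assignment for $\cC$ determines states on $P_0$, and translating
the assignment by $t$ translates the states by $2\nu t$. Each state is a
function of one variable, or of the variables of one clause, at a nearby
cell, and some states are constant. If all clauses hold at the cells near
$x\in\Xi$, then $x$ lies in exactly $[x\in Z_0]$ of the sets $p+g_pT$ with
$p\in P_0$.
\end{enumerate}
Here a cell $z$ is near a point $x$ if $|2\nu z-x|$ is at most a fixed
polynomial in the size of $\cC$.
\end{theorem}

\begin{figure}[ht]
\centering
\begin{minipage}{0.55\textwidth}
\begin{verbatim}
 1                 + o +
 0                 o   o
-1       o - o - o + o + o - o - o
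-2       |           |           |
-3       o           o           o
-4   + o +       + o +       + o +
-5   o           o           o
-6   + o +       + o +       + o +
-7       o           o           o
-8       |           |           |
-9       o - o - o - o - o - o - o
\end{verbatim}
\end{minipage}
\caption{The drawing of a clause. Rows are labeled by imaginary part, and
columns have real parts $-8,\dots,6$. Circles are slots, dashes are
horizontal sites, bars are vertical sites, and plus signs are corners.}
\label{clause}
\end{figure}

\begin{proof}
We will take $T=\{1\}\cup S$, where $S=-S$ consists of long vectors. Call
the states $\pm1$ \emph{horizontal} and the states $\pm i$ \emph{vertical}.
A site $p$ in state $g$ covers its \emph{tip} $p+g$. It also covers $p+S$ if
$g$ is horizontal, and $p+iS$ if $g$ is vertical.

\emph{Drawings.} We first consider tips only. A \emph{drawing} is a finite
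set of slots and sites in $\Zi$. Each site is designated as horizontal, as
vertical, or as a \emph{corner}, which may take any state. The corners come
in groups $\{c\pm1\pm i\}$, called \emph{rotors} with center $c$. A rotor
has \emph{value} $1$ if $c\pm(1+i)$ are horizontal and its other two corners
are vertical. It has value $0$ in the opposite situation.

The drawing of a name is a rotor centered at $0$, together with the slots
$\pm1,\pm i$. For either value of the rotor, the tips can cover these slots.

The drawing of a clause is shown in Figure \ref{clause}. Its rotors have
centers $0$, $c_1=-7-5i$, $c_2=-1-5i$ and $c_3=5-5i$. Suppose that the sites
obey their designations and that the tips partition the slots. The top rotor
must cover $-1$, $i$ and $1$, so it covers exactly one of the three
\emph{exits} $-2-i$, $-i$, $2-i$. From the $j$th exit, a path of alternating
slots and sites runs through the rotor at $c_j$ to the slot $-9i$. If the
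top rotor covers this exit, then all sites on the path point toward $-9i$
along the path, and the rotor at $c_j$ has value $1$. Otherwise they all
point back, and it has value $0$. So exactly one of the three lower rotors
has value $1$. Each of the three cases occurs, with the top rotor having
value $1$, $1$ and $0$ respectively.

\emph{Placing the drawings.} Introduce an unknown $p_w\in\Xi$ for each name
or clause $w$. Introduce an unknown $q_\iota\in\Zi$ for each pair
$\iota=(\kappa,j)$, where $\kappa$ is a clause and $j\in\{1,2,3\}$. If
$(v,n)$ is the $j$th entry of $\kappa$, put
\[
\tilde q_\iota=q_\iota+p_\kappa-p_v+c_j+2-2\nu n .
\]
Let $S$ consist of all $\pm q_\iota$ and $\pm\tilde q_\iota$.

Consider the non-zero linear forms in the unknowns whose coefficients lie in
$\Zi$ and have absolute values summing to at most $20$. We choose the
unknowns so that each such form has distance more than $1000$ from
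$\rho\Zi$. There are polynomially many forms, and each excludes a bounded
number of residues modulo $\rho$ for its last unknown. So the choice can be
made one unknown at a time, with $|\rho|$ polynomially bounded. We also
require $|\rho|^2>7(4|T|+1)^2$.

For each $w$ and all $q,q'\in S$, place the following sites and slots, and
repeat them with periods $2\nu\Zi$. Positions are relative to the stated
origin, and $c$ runs over the rotor centers of the drawing of $w$.
\begin{center}
\begin{tabular}{l|l|l}
origin & sites & slots\\ \hline
$p_w$ & the sites of $w$ & the slots of $w$\\
$p_w+q$ & $c\pm1$ & the corners and horizontal sites of $w$\\
$p_w+iq'$ & $c\pm i$ & the corners and vertical sites of $w$\\
$p_w+q+iq'$ & none & $c\pm1$, $c\pm i$
\end{tabular}
\end{center}
We call the sites in the second and third rows \emph{helpers}.

Two origins with different linear parts are far apart modulo $\rho$.
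Comparing coefficients, the only pairs with equal linear parts are
\[
(p_\kappa+q_\iota,\ p_v+\tilde q_\iota)\quad\text{and}\quad
(p_\kappa-\tilde q_\iota,\ p_v-q_\iota),
\]
which we call \emph{links}, and the same pairs with some $iq'$ added. In
each pair the second origin, translated by $2\nu n$, lies at $c_j+2$
relative to the first. At a link the two pictures have only the slots
$c_j+1\pm i$ and the helper $c_j+1$ in common. We count these two slots once
and delete this helper. At a link plus $iq'$, the two pictures have only the
slot $c_j+1$ in common, and we delete it.

We add the images of everything under $K$. The coefficients of the $p_w$ in
any origin sum to $1$, and adding an element of $KS$ does not change this
sum. In the image under $h\in K$ the sum is $h$. So the four images do not
interact. The sites placed so far, taken modulo $2\nu$, are distinct modulo
$\rho$, and the same holds for the slots.

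\emph{Padding.} Put $T^*=\{0\}\cup KT$. The group $K$ acts freely on
$\Xi/2$, and hence on $\Xi/2\rho$. For each $K$-orbit in $\Xi/2\rho$ that
contains no site, we choose a lift $d\in\Xi$ of one of its classes. We
require the four sets $hd+T^*$, $h\in K$, to be disjoint modulo $\nu$ from
one another and from $p+T^*$ for every earlier site $p$. There are
$|\rho|^4$ lifts that are distinct modulo $\nu$. Since $1-h$ is invertible
modulo $\nu$ for $h\neq1$, at most $(4|\rho|^2+3)|T^*|^2<|\rho|^4$ of them
are excluded. Add the site $d$ and the slots $d+T$, with their images under
$K$ and $2\nu\Zi$. At least one orbit is treated in this way, since the
earlier sites were distinct modulo $\rho$.

Let $P_0$ and $Z_0$ consist of the unrotated sites and slots. Then (1)
holds. Each padding site can cover only its own slots, and no other site can
cover them.

\emph{Proof of (2).} Consider a solution of the puzzle. A site designated
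horizontal has a horizontal state, since otherwise it would cover a point
near $p_w+iq'$ that is not a slot. In the same way, a site designated
vertical has a vertical state. A helper near $p_w+q$ is vertical, since
there are no slots near $p_w+2q$. Likewise a helper near $p_w+iq'$ is
horizontal.

Near $p_w+iq'$, the tip of the helper $c+i$ covers one of the slots
$c+i\pm1$. The other can be covered only by the corresponding corner of $w$,
in a vertical state. So exactly one of the two upper corners of each rotor
is vertical, and the same holds for the two lower corners. Near $p_w+q$ at
least one of the helpers $c\pm1$ remains, and it shows that exactly one of
the two corners on its side is horizontal. Hence every rotor has a value.

At a link, the slot $c_j+1+i$ can be covered only by the upper right corner
of the rotor at $c_j$ or by the upper left corner of the rotor of $v$, in a
horizontal state. So these two rotors have the same value. Let $x_v(z)$ be
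the value of the rotor centered at $p_v+2\nu z$. The discussion of Figure
\ref{clause} shows that every clause holds at every cell. This proves (2).

\emph{Proof of (3).} Given an assignment, give the rotor at $p_v+2\nu z$ the
value $x_v(z)$. Fill each clause drawing in a fixed way according to which
of its three variables equals $1$. Point each helper at the one slot of its
pair that is not covered by a corner, and give each padding site in $P_0$
the state $1$. Where a clause fails, give its sites and helpers the state
$1$. Where the clauses hold, the slots in the first three rows of the table
are covered exactly once. Each slot in the fourth row is covered by the
helper with the same relative position, and nothing else is covered.
\end{proof}

\section{Puzzles as rules}\label{rules}

A puzzle comes with prescribed sets of sites and slots, whereas rules are
invariant under all translations. We make the rules produce these sets by a
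swap of the kind used in \cite{BMR}. Each rotated tile gives up a hole in
the shape of the mirror image of one period of $P$, and each reflected tile
gains a part in the shape of one period of $P$. The parts then fill the
holes only if the tiles are arranged in these same patterns.

Multiply the puzzle of Theorem \ref{puzzle} by $2\bar\nu$, keeping the names
$T,P,Z,P_0,Z_0$. Put $L=2\bar\nu\Zi$ and $N=4|\nu|^2$. Then $T\subset L$,
and $P$ and $Z$ are $N\Zi$-invariant subsets of one coset of $L$ in $\Zi$.
The cell $z$ now corresponds to the point $Nz$. Let $P^\circ$ and $Z^\circ$
be sets of representatives of $P$ and $Z$ modulo $N$. Since $\nu$ and
$\bar\nu$ are coprime, Theorem \ref{puzzle}(1) shows that the points of
$P^\circ$ are distinct modulo $\bar L$, and so are those of $Z^\circ$.

We identify sets with their indicator functions. For $A\subset\Gamma$ and
$z\in\Zi$ put
\begin{align*}
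C(z)&=\#\{(x,g)\in A: g\in K,\ z=x\},\\
W(z)&=\#\{(x,g)\in A: g\in K,\ z\in x+gT\}.
\end{align*}
Define $C'$ and $W'$ in the same way, using $g\notin K$. We say that $A$ is
\emph{standard} on a region if $C=P$, $W=Z$, $C'=\bar P$ and $W'=\bar Z$ on
that region.

\begin{theorem}\label{swap}
From a system $\cC$ one can compute in polynomial time a set of rules
$\cR(\cC)$ with the following properties.
\begin{enumerate}
\item If $A$ is standard within a certain polynomially bounded distance of
$z$, then $A$ passes the tests located at $z$.
\item If $A$ is a solution, then $C=P+t$ and $W=Z+t$ for some $t\in\Zi$, and
every period of $A$ lies in $N\Zi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Omega\ni0$ be a set of representatives of $4\bar\nu\rho\Zi$ modulo
$N$. By Theorem \ref{puzzle}(1), the convolution $P*\Omega$ is a coset of
$L$. Choose sets $R_1\supset\overline{P^\circ}$ and
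$R_2\supset\overline{Z^\circ}$ of representatives of $\Zi/L$. We impose the
following equations.
\begin{enumerate}
\item[(a)] $C*(\Omega+R_1)=1$ and $C*(\Omega+R_2)=1$.
\item[(b)] The two equations obtained from the first by moving one point of
$\Omega+R_1$ by $N$ or by $iN$.
\item[(c)] The two equations obtained from the first by moving one point of
$R_1$ by $2\bar\nu$ or by $2i\bar\nu$.
\item[(d)]
$C*\big((\Omega+R_1)\setminus\overline{P^\circ}\big)+C'*P^\circ=1$.
\item[(e)]
$C*\big((\Omega+R_2)\setminus\overline{Z^\circ}\big)+W'*P^\circ=1$.
\end{enumerate}
Evaluated at $z$, each equation says that exactly one $(x,g)\in A$ has
$z-x\in U_g$, for certain finite sets $U_g$. In (e) this uses that the sum
$gT+P^\circ$ is direct, because $gT\subset\bar L$ for $g\notin K$. So the
equation says that $A$ passes the test $z+O$, where
$O=\{(-u,g):g\in G,\ u\in U_g\}$. Let $\cR(\cC)$ consist of these eight
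rules. Then $A$ is a solution exactly when $hA$ satisfies (a)--(e) for every
$h\in G$.

A standard set satisfies (a), (b) and (c), since $P$ is $N\Zi$-invariant and
$P*\Omega$ is a coset of $L$. It satisfies (d) and (e) because
\[
\bar P*P^\circ=P*\overline{P^\circ}\qquad\text{and}\qquad
\bar Z*P^\circ=P*\overline{Z^\circ}.
\]
Being standard is preserved by $G$, and each equation has polynomially
bounded range. This proves (1).

Now let $A$ be a solution. Subtracting (a) from (b) shows that $C$ is
$N\Zi$-invariant. Subtracting (a) from (c) shows that $C*\Omega$ is constant
on each coset of $L$. By (a) these constants sum to $1$. So $C$ is a subset
of one coset of $L$, and it has a set $C^\circ$ of representatives modulo
$N$ with $|C^\circ|=|P^\circ|$. The same argument for the mirror image of
$A$ shows that $C'$ is a non-empty subset of one coset of $\bar L$. This
coset also supports $W'$.

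Subtracting (a) from (d) and (e) gives two identities between sums of
translated functions:
\[
\sum_{p\in P^\circ}(C'+p)=\sum_{c\in C^\circ}(\bar P+c),\qquad
\sum_{p\in P^\circ}(W'+p)=\sum_{c\in C^\circ}(\bar Z+c).
\]
Each term is supported on one coset of $\bar L$. The terms on the left lie
in different cosets, and both sides have the same number of terms. So the
terms agree in pairs, with the same pairing in both identities. One such
pair gives $C'=\bar P+c-p$ and $W'=\bar Z+c-p$. Applying this to the mirror
image of $A$ gives $C=P+t$ and $W=Z+t$.

Finally, a period of $A$ preserves $C'$, so it lies in $\bar L$. It also
preserves $P$, so it lies in $N\Zi$.
\end{proof}

\section{Rules that simulate themselves}\label{fixed}

Durand, Romashchenko and Shen use Kleene's recursion theorem to build Wang
tiles whose blocks behave like the tiles themselves \cite{DRS}. We follow
their method. The additional point is property (2) below, which says that
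each small tile can be charged to a single large tile.

\begin{theorem}\label{subst}
There are a finite set of rules $\cR$ with solution set $\cS$, positive
integers $k\geq2$, $N$ and $r$, and a map $\sigma\colon\cS\to\cS$ satisfying
$\sigma(\beta A)=\beta^{(k)}\sigma(A)$ for $\beta\in\Gamma$, with the
following properties.
\begin{enumerate}
\item The set $\cS$ is non-empty, and no solution has a non-zero period.
\item For each $n\geq1$ and $\gamma\in\Gamma$ there is a finite set
$U\subset\Gamma$, located within $2r$ of $\gamma(0)/k^n$, such that
$[\gamma\in\sigma^n(A)]=|A\cap U|$ for all $A\in\cS$.
\item There is an element of $\Gamma$ whose translates by $N\Zi$ all lie in
$\sigma(A)$ for every $A\in\cS$.
\item Modulo translation by $k^n\Zi$, there are at most $8(k^2-1)^n$
elements $\gamma$ for which $[\gamma\in\sigma^n(A)]$ depends on $A\in\cS$.
\end{enumerate}
\end{theorem}

\begin{proof}
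We consider deterministic Turing machines $M$ with a one-way tape and a
distinguished \emph{firing} state, in which each tape symbol carries three
bits $m_0,m_1,m_2$. Given $M$ and $s\geq1$, put $B=2^s$. We first define a
system $\cC(M,s)$.

\emph{The system.} Each cell $z$ carries \emph{control bits}, which record
coordinates $a,b\in\{0,\dots,B-1\}$, a tape symbol, the state of the head if
it is present, and a bit $f$. We require $a$ to increase by one modulo $B$
from $z$ to $z+1$, and $b$ to do so from $z$ to $z+i$, while the other
coordinate is unchanged. This divides the cells into $B\times B$ blocks.

In each block, row $0$ must show the initial configuration of $M$ on input
$1^s$. Each later row must follow from the row below by one step of $M$,
with a halted configuration simply repeated. The bit $f$ must be constant
along each row of a block. At the head, it must equal $1$ exactly when the
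state is the firing state.

Each cell also carries four \emph{data bits} $y,y',u,u'$. They satisfy the
following equations of integers, in which the control bits are read at $z$:
\begin{equation}\label{data}
\begin{aligned}
{}[b>0]\,y(z)&=[b>0]\,y(z-i),\\
y'(z)&=[b>0]\,y'(z-i)+[b=0]\,y(z-i),\\
u'(z)&=[a>0]\,u'(z-1)+fm_1\,y(z),\\
u(z)&=[a>0]\,u(z-1)+[a=0]\,u'(z-1)\\
&\qquad+fm_0\,y(z)+fm_2\,y'(z),\\
[a=B-1]\,u(z)&=[a=B-1]\,f.
\end{aligned}
\end{equation}

All these conditions are checked by a circuit that reads the $3\times3$
cells around $z$. We build it as follows. It first checks the control bits
and computes the coefficients in \eqref{data}, without reading any data
bits. It next forms each term of \eqref{data} with one gate. It then checks
each equation by a separate subcircuit, which reads only the terms of that
equation. Finally it takes the conjunction of all the checks. Let $\cC(M,s)$
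be the system saying that this circuit outputs $1$ at every cell. For fixed
$M$, it is computable in time polynomial in $s$.

Suppose that $s<B/4$ and that $M$ halts on $1^s$ in fewer than $B/4$ steps.
Then the control bits are unique up to translation, and we place the block
with index $q\in\Zi$ at the cells $Bq+a+ib$. In a solution, $y$ has a
constant value $Y_a(q)$ on column $a$ of this block, and $y'=Y_a(q-i)$
there. The bits $u,u'$ vanish on rows with $f=0$. On a row with $f=1$ they
are partial sums in the equation
\begin{equation}\label{fired}
\sum_a\big(m_0(a)Y_a(q)+m_1(a)Y_a(q-1)+m_2(a)Y_a(q-i)\big)=1,
\end{equation}
where $m_j(a)$ is read from the tape at that step. We say that $M$
\emph{fires} this equation. Thus the solutions of $\cC(M,s)$ are the
translates of the assignments given by $\{0,1\}$-valued functions $Y_a$ that
satisfy all fired equations for all $q$.

\emph{The machine.} By the recursion theorem, a machine may begin by
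obtaining its own description \cite[Section 6.1]{Sipser}. Let $M$ do so and
then, on input $1^s$, compute $\cR=\cR(\cC(M,s))$. It chooses a square,
centered at $0$ and of polynomial size, such that the set $H$ of elements of
$\Gamma$ located in this square contains $hO$ for all $h\in G$ and
$O\in\cR$. It reserves two columns for each $\gamma\in H$, whose functions
we call $Y_\gamma$ and $Y^-_\gamma$. It then fires the equations
\begin{align*}
Y_\gamma(q)+Y^-_\gamma(q)&=1 &&(\gamma\in H),\\
Y_\gamma(q)+Y^-_{t+\gamma}(q-t)&=1
  &&(t\in\{1,i\},\ \gamma\in H,\ t+\gamma\in H),\\
\textstyle\sum_{\gamma\in hO}Y_\gamma(q)&=1 &&(h\in G,\ O\in\cR),
\end{align*}
and halts. The first two families say that, for some $A\subset\Gamma$,
\begin{equation}\label{literal}
Y_\gamma(q)=[q+\gamma\in A],\qquad Y^-_\gamma(q)=[q+\gamma\notin A].
\end{equation}
The third family then says that $A$ passes the tests located at $q$.

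The running time of $M$ is polynomial in $s$, so it is less than $B/4$ for
large $s$. Let $N$ be as in Section \ref{rules} and put $k=NB$. Several
distances below are bounded by polynomials in $s$. Let $r$ be a common
polynomial bound, and fix $s$ so large that also $k>1000r$.

Suppose that a solution of $\cR$ has period $t$. By Theorems \ref{swap}(2)
and \ref{puzzle}(2), $t/N$ is a Gaussian integer and is a period of a
solution of $\cC(M,s)$. The coordinates force $t/N\in B\Zi$. Then
\eqref{literal} gives a solution of $\cR$ with period $t/k$. Repeating the
argument shows that $t=0$.

\emph{The map $\sigma$.} Let $A$ be any subset of $\Gamma$. Define the
functions $Y_a$ by \eqref{literal} on the reserved columns, and as $0$ on
the others. Define $u,u'$ by \eqref{data}, truncating sums at $1$. Evaluate
the gates and their auxiliary variables. This is an assignment for
$\cC(M,s)$, so Theorem \ref{puzzle}(3) gives states $g_p$ on $P_0$. Put
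\[
\sigma_0(A)=\{(p,g_p):p\in P_0\},\qquad
\sigma(A)=\bigcup_{h\in G}h\,\sigma_0(h^{-1}A).
\]
The eight parts lie in the disjoint sets $h(P_0\times K)$. Since
$\sigma_0(q+A)=kq+\sigma_0(A)$, we have
$\sigma(\beta A)=\beta^{(k)}\sigma(A)$. The constant states give (3).

The clauses hold throughout block $q$ if $A$ passes the tests located at $q$
and $q+1$. By Theorem \ref{puzzle}(3), $\sigma(A)$ is standard at a point if
the nearby clauses hold for all eight sets $h^{-1}A$. So Theorem
\ref{swap}(1) gives the following.
\begin{enumerate}
\item[($*$)] If $A$ passes the tests located within $\varrho$ of $x$, then
$\sigma(A)$ passes those located within $k(\varrho-5)$ of $kx$.
\end{enumerate}
In particular $\sigma(\cS)\subset\cS$. Moreover, at cells with $a,b\geq B/4$
all data bits vanish, whatever $A$ is. The middle square of each block
consists of such cells, and the discs of radius $k/5$ about the points of
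$k\Xi$ are permuted by $G$. This gives a second property.
\begin{enumerate}
\item[($**$)] Within $k/5$ of any point of $k\Xi$, the set $\sigma(A)$ is
independent of $A$ and passes all tests.
\end{enumerate}
By ($*$) and ($**$), the sets $\sigma^n(\emptyset)$ pass all tests on larger
and larger discs. Translating and passing to a limit gives a solution. This
completes the proof of (1).

\emph{Proof of (2).} Call a collection of functions on $\cS$ \emph{simple}
if there is one test $\beta O$ such that they all depend only on the unique
element of $A\cap\beta O$. Constants are simple. So is $[\alpha\in A]$,
since each $\alpha\in\Gamma$ lies in some test. For a fixed $q$, the terms
of one fired equation form a simple collection. Indeed, they are either
$[\alpha\in A]$ and $[\alpha\notin A]$ for one $\alpha$, or the indicators
of the elements of one test.

Each data bit is a constant, one of the functions \eqref{literal}, or a
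partial sum of one fired equation, so it is simple. In any one of the
equations \eqref{data}, the terms with non-zero coefficient either are all
equal or are all sums of terms of one instance of \eqref{fired}. So they
form a simple collection. All checks output $1$ when $A\in\cS$. By the
design of the circuit, the inputs of each gate therefore form a simple
collection, and so do the variables of each clause.

By Theorem \ref{puzzle}(3), the function $[\gamma\in\sigma(A)]$ is simple.
The test can be chosen with all its elements located within $r$ of
$\gamma(0)/k$. Let $U$ consist of those of its elements for which the
function equals $1$. This proves (2) for $n=1$.

For general $n$, repeated substitution writes $[\gamma\in\sigma^n(A)]$ as a
sum of terms $[\alpha\in A]$, with $\alpha$ located within
$r+r/k+\dots\leq2r$ of $\gamma(0)/k^n$. No $\alpha$ occurs twice, because
every element of $\Gamma$ lies in some solution and the sum is at most $1$.

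\emph{Proof of (4).} For $0\leq j<n$, the value $[\gamma\in\sigma^n(A)]$
depends only on the elements of $\sigma^{n-j}(A)$ located within $2r$ of
$\gamma(0)/k^j$. Write the two coordinates of $\gamma(0)$, modulo $k^n$, in
base $k$. If both $j$th digits equal $k/2$, then $\gamma(0)/k^j$ is within
$2$ of $k\Xi$, and the value is constant by ($**$). There are $(k^2-1)^n$
locations for which this happens for no $j$.
\end{proof}

\section{Substitutions as rep-tiles}\label{reptiles}

From now on $\cR$ is the set of rules in Theorem \ref{subst}, and $Q$ is its
tile. The idea of the next proof is that almost all small tiles in
$\sigma^n(A)$ do not depend on $A$, so they can be swapped freely between
supertiles. We use most of them to give the supertile nearly the shape of
$Q$, and a few to make it connected. We then iterate and pass to the limit,
as is done to redraw pseudo-self-similar tilings in \cite{PS}.

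We use Hutchinson's theorem \cite{Hutchinson}: for finitely many
contractions $f_d$ of the plane there is a unique non-empty compact set $X$
with $X=\bigcup_d f_d(X)$, and the iterates of any non-empty compact set
under $Y\mapsto\bigcup_d f_d(Y)$ converge to $X$ in the Hausdorff metric.

\begin{theorem}\label{approx}
For every $\varepsilon>0$ there is a connected rep-tile $X$ with
$E(X)<\varepsilon$. It is the closure of its interior, and its boundary has
area zero.
\end{theorem}

\begin{proof}
Fix a closed disc $\Sigma_0$ about $0$, of radius at least $2r$, that
contains $Q$ and the locations of the elements of $F_0$. We will choose a
large number $\ell$ and then a much larger integer $n$. Put $\lambda=k^n$
and
\[
\Sigma=\Sigma_0\cup[-\ell,\ell]\cup[-i\ell,i\ell].
\]
Constants in $O(\cdot)$ do not depend on $\ell$ or $n$, and $o(\cdot)$
refers to $n\to\infty$ with $\ell$ fixed. Call $\gamma$ \emph{forced} if it
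lies in $\sigma^n(A)$ for every $A\in\cS$, \emph{absent} if it lies in none,
and \emph{variable} otherwise. These types are constant on each coset
$\Gamma^{(\lambda)}\gamma$.

\emph{Reserved tiles.} Take a maximal $\ell/8$-separated subset of
$\lambda\Sigma$. For each of its points $x$ in turn, we choose a forced
element located within $\ell/8$ of $x$, in a coset not used before. To see
that this is possible, note that Theorem \ref{subst}(3) provides at least a
constant times $\ell^2$ candidates, in different cosets when $\lambda>\ell$.
The choice made for an earlier point $x'$ excludes at most one of them, and
does so only if $x'$ is within $\ell/4$ of the orbit $\Gamma^{(\lambda)}x$.
This orbit has $O(\ell)$ points within $\ell/4$ of $\lambda\Sigma$, and each
accounts for $O(1)$ points $x'$. So a candidate remains when $\ell$ is
large.

Let $\Theta$ be the set of chosen elements. It has $O(\lambda^2/\ell^2)$
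elements coming from $\Sigma_0$ and $O(\lambda)$ coming from the two
segments.

\emph{The supertile.} From each coset choose a representative $\gamma$,
using the element of $\Theta$ if there is one. We choose a finite set
$U_\gamma$ with $[\gamma\in\sigma^n(A)]=|A\cap U_\gamma|$ for all
$A\in\cS$, as follows.
\begin{enumerate}
\item[(i)] If $\gamma$ is absent, take $U_\gamma=\emptyset$.
\item[(ii)] If $\gamma$ is variable, use Theorem \ref{subst}(2).
\item[(iii)] If $\gamma\in\Theta$, take $U_\gamma=O_0$.
\item[(iv)] For any other forced $\gamma$, choose $\beta$ and $j$ with
$\gamma(0)/\lambda\in\beta\Delta_j$, and take $U_\gamma=\beta O_j$.
\end{enumerate}
Let $D$ be the set of all $(\alpha^{(\lambda)})^{-1}\gamma$, where $\gamma$
is a representative and $\alpha\in U_\gamma$. For $A\in\cS$ and
$\beta\in\Gamma$, the number of ways to write $\beta^{(\lambda)}\gamma$ as
$a^{(\lambda)}d$ with $a\in A$ and $d\in D$ is
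\[
|\beta^{-1}A\cap U_\gamma|=[\gamma\in\sigma^n(\beta^{-1}A)]
=[\beta^{(\lambda)}\gamma\in\sigma^n(A)].
\]
Hence
\begin{equation}\label{digits}
\sigma^n(A)=\bigsqcup_{a\in A}a^{(\lambda)}D .
\end{equation}
Since $A$ and $\sigma^n(A)$ have the same density, $|D|=\lambda^2$.

Case (ii) contributes $o(\lambda^2)$ elements to $D$, by Theorem
\ref{subst}(2) and (4), and they are located in $\lambda\Sigma_0$. Case
(iii) contributes the set $F_0^{(\lambda)}\Theta$, which contains $\Theta$.
In case (iv) we have $\alpha=\beta f^{-1}$ with $f\in F_j$, so the element
contributed is located in $\lambda f\Delta_j\subset\lambda Q$.

\emph{The rep-tile.} Let $X$ be the non-empty compact set with
\[
X=\bigcup_{d\in D}\lambda^{-1}dX .
\]
For large $\ell$ and $n$ it lies within $3\ell$ of $0$. Put $Q_0=Q$ and
$Q_{j+1}=\lambda^{-1}DQ_j$. By \eqref{digits},
$AQ_{j+1}=\lambda^{-1}\sigma^n(A)Q_j$. Lemma \ref{rigid} and induction show
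that $AQ_j$ is the whole plane for all $j$ and all $A\in\cS$. Since
$Q_j\to X$, the set $AX$ is also the whole plane. So $X$ has non-empty
interior, and $\area(X)\geq\area(Q)$.

Each of the $\lambda^2$ pieces $\lambda^{-1}dX$ has area
$\area(X)/\lambda^2$, so their interiors are disjoint. Thus $X$ is a
rep-tile. Every point of $X$ lies in arbitrarily small pieces of the
iterated subdivision, so $X$ is the closure of its interior. For some $j$,
one piece of the $j$th subdivision lies in the interior of $X$. Then
$\partial X$ is covered by the boundaries of the other pieces, so
$\area(\partial X)\leq(1-\lambda^{-2j})\area(\partial X)$. Hence
$\area(\partial X)=0$.

\emph{The distance to $Q$.} The pieces from case (iv) lie within
$3\ell/\lambda$ of $Q$. The other pieces make up a fraction
$O(\ell^{-2})+o(1)$ of all the pieces. Therefore
\[
\area(X)\leq\area(Q)+o(1)+\big(O(\ell^{-2})+o(1)\big)\area(X),
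\]
and $\area(X)\leq2\area(Q)$ for large $\ell$ and $n$. Apart from
$o(\lambda^2)$ of them, the other pieces lie within $O(1)$ of $0$. So the
integral of $(1+|z|)^2$ over $X\setminus Q$ is $O(\ell^{-2})+o(1)$. Since
$Q$ is bounded and $\area(Q\setminus X)\leq\area(X\setminus Q)$, we get
$E(X)=O(\ell^{-2})+o(1)$. This is less than $\varepsilon$ for suitable
$\ell$ and $n$.

\emph{Connectedness.} Call a finite subset of $\Gamma$ \emph{chained} if the
closed discs of radius $\ell/2$ about its locations have connected union.
The set $\lambda F_0\Sigma$ is connected. Each of its points is within
$\ell/4$ of a location of $D$, and each location of $D$ is within $\ell/8$
of it. So $D$ is chained.

Suppose that $a,a'\in\Gamma$ are located at most $\ell$ apart. Then the
horizontal segment of $a\Sigma$ meets the vertical segment of $a'\Sigma$. So
$a^{(\lambda)}D$ and $a'^{(\lambda)}D$ have elements located at most
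$\ell/2$ apart. By induction, the sets $D_1=D$ and
$D_{j+1}=D_j^{(\lambda)}D$ are all chained. If $Y$ is the closed disc of
radius $\ell/2$ about $0$, then its $j$th iterate is $\lambda^{-j}D_jY$,
which is connected. Hence the limit $X$ is connected.
\end{proof}

\section{Aperiodicity}\label{aperiodic}

We have little control over the fine structure of $X$, and we do not try to
list its tilings. Instead we show that a tiling by any shape close to $Q$
can be straightened to a tiling by $Q$. We use Hadamard's inverse function
theorem \cite{Hadamard}: a smooth map $f\colon\mathbb{R}^2\to\mathbb{R}^2$
whose derivative is everywhere invertible, with $\|(df)^{-1}\|$ bounded, is
a diffeomorphism.

\begin{theorem}\label{stable}
There is an $\varepsilon>0$ with the following property. If $X$ is compact,
$\area(\partial X)=0$ and $E(X)<\varepsilon$, then no tiling by congruent
copies of $X$ is invariant under a non-zero translation.
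\end{theorem}

\begin{proof}
Consider a tiling by the sets $\phi X$, $\phi\in\Phi$, where $\Phi$ contains
one isometry for each tile. If the tiling is invariant under a non-zero
translation $\tau$, we may choose $\Phi$ so that $\tau\Phi=\Phi$. Almost
every point lies in exactly one tile.

For small $\varepsilon$ we have $\area(X\cap Q)\geq\frac12\area(Q)$. So at
most $ct^2$ elements of $\Phi$ are located in any disc $V$ of radius
$t\geq1$, where $c$ depends only on $Q$. Therefore
\begin{equation}\label{error}
\int_V\Big|1-\sum_{\phi\in\Phi}1_{\phi Q}\Big|
\leq\int_{X\triangle Q}\#\{\phi\in\Phi:\phi(z)\in V\}\,dz\leq ct^2E(X).
\end{equation}
Taking $t=1$, we see that for small $\varepsilon$ every point is within
$t_0$ of a location of $\Phi$, where $t_0$ depends only on $Q$.

Fix $t$ much larger than $t_0$ and the sizes of the rules, and then fix
$\delta>0$ small in terms of $t$. Call two isometries $\delta$-close if they
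differ by at most $\delta$ on the unit disc. We claim that the following
holds when $\varepsilon$ is small enough.
\begin{enumerate}
\item[($\dagger$)] For each $\phi\in\Phi$ there is an $A_\phi\in\cS$ such
that each element of either of the sets $\phi^{-1}\Phi$ and $A_\phi$, if it
is located within $t$ of $0$, is $\delta$-close to exactly one element of
the other.
\end{enumerate}
Otherwise there is a sequence of counterexamples $\phi^{-1}\Phi$ with
$E(X)\to0$. By the bound $ct^2$, a subsequence converges to a locally finite
family of isometries, counted with multiplicity, that contains the identity.
By \eqref{error} this family gives a tiling by $Q$. By Lemma \ref{rigid} it
is a solution, so ($\dagger$) holds for late terms of the subsequence. This
is a contradiction.

If $\phi,\psi\in\Phi$ are located at most $t$ apart, let $g(\phi,\psi)$ be
the element of $\Gamma$ that is $\delta$-close to $\phi^{-1}\psi$. Since
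$\Gamma$ is discrete and $\delta$ is small,
$g(\phi,\psi)g(\psi,\chi)=g(\phi,\chi)$ whenever all three are defined. The
open discs of radius $2t_0$ about the locations of $\Phi$ cover the plane,
and $g$ is a $\Gamma$-valued cocycle on this cover. Since the plane is
simply connected, there is a map $\theta\colon\Phi\to\Gamma$ with
\begin{equation}\label{develop}
\theta(\phi)^{-1}\theta(\psi)=g(\phi,\psi)
\end{equation}
whenever the two discs meet. Following a chain of discs along a segment
shows that \eqref{develop} holds whenever $\phi$ and $\psi$ are located at
most $t/2$ apart.

We next show that $\theta$ is injective and that $\theta(\Phi)$ is a
solution. Take a smooth partition of unity $(\eta_\phi)$ subordinate to the
cover, with derivatives bounded in terms of $c$ and $t_0$. Put
\[
f(z)=\sum_{\phi\in\Phi}\eta_\phi(z)\,\theta(\phi)\phi^{-1}(z).
\]
By \eqref{develop}, the isometries $\theta(\phi)\phi^{-1}$ that contribute
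at a point agree near that point up to $O(\delta)$. So $df$ is everywhere
within $\frac12$ of an orthogonal map, and
$|f(\phi(0))-\theta(\phi)(0)|\leq1$. By Hadamard's theorem $f$ is a
diffeomorphism, and both $f$ and $f^{-1}$ are $2$-Lipschitz.

Consequently, if $\theta(\phi)$ and $\theta(\psi)$ are located at most $t/5$
apart, then $\phi$ and $\psi$ are located at most $t/2$ apart. It follows
from \eqref{develop} and ($\dagger$) that $\theta$ is injective, and that
$\theta(\Phi)$ agrees with the solution $\theta(\phi)A_\phi$ within $t/5$ of
$\theta(\phi)(0)$. Every point of the plane is within $2t_0+1$ of some
$\theta(\phi)(0)$. So $\theta(\Phi)$ passes every test.

Finally, suppose that $\tau\Phi=\Phi$ for a non-zero translation $\tau$.
Since $g(\tau\phi,\tau\psi)=g(\phi,\psi)$, equation \eqref{develop} shows
that $\beta=\theta(\tau\phi)\theta(\phi)^{-1}$ does not depend on $\phi$.
Then $\beta$ preserves $\theta(\Phi)$, and it has infinite order because
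$\theta$ is injective. So $\beta^4$ is a non-zero translation that preserves
a solution. This contradicts Theorem \ref{subst}(1).
\end{proof}

Applying Theorem \ref{approx} with the $\varepsilon$ of Theorem \ref{stable}
proves Theorem \ref{main}.

\end{document}
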